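\documentclass[11pt]{amsart}

\usepackage{hyperref}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Global solutions of the generalized KdV equation]{on global solutions of the quartic and the mass-critical KdV equation for all Sobolev exponents above scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the quartic Korteweg-de Vries equation is globally well posed in $H^{s}(\R)$ for all $s>-\frac16$. We also prove that the focusing mass-critical generalized KdV equation is globally well posed in $H^{s}(\R)$ for all $s>0$ if the mass is less than that of the ground state. In both cases this is the whole range above the scaling exponent. The proof splits the solution into a large part, controlled by a conservation law, and a rough part that evolves almost linearly. It shows that the admissible time step grows by a power of the splitting frequency whenever that frequency is multiplied by a constant.
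\end{abstract}

\maketitle

\section{introduction and main result}

The subject of this paper is the global existence of rough solutions of the generalized Korteweg-de Vries equation
\begin{equation}
\label{maineq}
\begin{cases} u_{t}+u_{xxx}+\mu(u^{k+1})_{x}=0 &,\ (t,x)\in\R^{2}\\
u(0,x)=u_{0}(x) &,\ x\in\R
\end{cases}
\end{equation}
where $k\geq3$ is an integer, $\mu=\pm1$ and $u_{0}\in H^{s}(\R)$ is real valued. The scaling of the equation preserves the norm of $\dot H^{s_{k}}$ with $s_{k}=\frac12-\frac2k$. Local wellposedness for all $s>s_{k}$ was proved in \cite{KPV} for $k\geq4$ and in \cite{GRU} for $k=3$. It is an old question whether the global theory has the same range as the local one.

For the quartic equation $k=3$, conservation of the $L^{2}$ norm gives global solutions if $s\geq0$. This was lowered to $s>-\frac1{42}$ in \cite{GPS} and to $s>-\frac1{24}$ in \cite{COR}. Closer to $s_{3}=-\frac16$, global solutions were known for small data and near solitons, see \cite{TAO1} and \cite{KM}. For the focusing mass-critical equation $k=4$, $\mu=1$, with mass below that of the ground state, global wellposedness was obtained for $s>\frac34$ in \cite{FOLP}, for $s>\frac35$ in \cite{FAR} and for $s>\frac6{13}$ in \cite{MSWX}, while $s_{4}=0$. The defocusing mass-critical equation was settled in \cite{DOD}. For even $k\geq6$ and $\mu=-1$ the range $s>\frac{4(k-1)}{5k}$ is due to \cite{FLP}. To our knowledge these are the best results available.

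Our starting point is the splitting method of \cite{BOU}, \cite{VV} and \cite{HYTSU}, which Chaichenets, Hundertmark, Kunstmann and Pattakos adapted in \cite{CHKP} to the cubic NLS in modulation spaces. There, depending on a parameter $N$, the data are written as a large function in the space of a conservation law plus a small function in a rougher space. The second function is propagated linearly, and after each short time step the interaction is added to the first. The steps need not have equal length. What matters is that the time they cover tends to infinity with $N$.

To state the result we need the energy
$$E(f)=\int_{\R}\Big(\frac12 f_{x}^{2}-\frac{\mu}{k+2}f^{k+2}\Big)\,dx$$
and the ground state $Q(x)=3^{\frac14}\cosh^{-\frac12}(2x)$, which solves $Q''+Q^{5}=Q$. Smooth solutions of (\ref{maineq}) conserve $E$ and the $L^{2}$ norm. We write $\|f\|_{p}$ for the norm of $L^{p}(\R)$. Global wellposedness means that the local solutions of Proposition \ref{local} below extend to all times and depend continuously on the data on every bounded time interval.

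\begin{theorem}
\label{main}
The Cauchy problem (\ref{maineq}) is globally well posed for $u_{0}\in H^{s}(\R)$ in each of the following cases:
\begin{itemize}
\item[(a)] $k=3$, $\mu=\pm1$ and $s>-\frac16$;
\item[(b)] $k=4$, $\mu=1$, $s>0$ and $\|u_{0}\|_{2}<\|Q\|_{2}$;
\item[(c)] $k\geq6$ is even, $\mu=-1$ and $s>\frac{3(k-4)}{4(k-2)}$.
\end{itemize}
Moreover, for all $t\in\R$,
\begin{equation}
\label{growth}
\|u(t)\|_{H^{s}}\leq C\exp\Big(C'\sqrt{\log(2+|t|)}\Big).
\end{equation}
The constant $C'$ depends only on $k$ and $s$. The constant $C$ depends in addition on an upper bound for $\|u_{0}\|_{H^{s}}$ and, in case (b), on a lower bound for $\|Q\|_{2}-\|u_{0}\|_{2}$.
\end{theorem}

\begin{remark}
Cases (a) and (b) cover every $s>s_{k}$. The condition on the mass in (b) cannot be relaxed, since there is a blow-up solution with $\|u_{0}\|_{2}=\|Q\|_{2}$, see \cite{MMR}. We do not reach the endpoints $s=s_{k}$ and we do not prove scattering. Case (c) is a by-product of the proof. It improves on \cite{FLP} for every $k$ (for $k=6$ from $\frac23$ to $\frac38$), but it does not come down to $s_{k}$.
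\end{remark}

\begin{remark}
The right side of (\ref{growth}) grows more slowly than every power of $|t|$. The estimate also holds for $s>1$, where the earlier bounds that we know of in cases (a) and (b) are polynomial, see \cite{STA}.
\end{remark}

\begin{remark}
We describe the proof. We split the solution at a frequency $R$ and call a time interval good if, during it, the high frequencies are almost free waves and the mass of the low frequencies obeys its local conservation law up to a bounded error. The low part may contain solitons, so it need not disperse. However, a free wave of much higher frequency travels faster than this mass and passes it only once. The resulting bilinear estimate depends only logarithmically on the length of the interval. It implies that on a good interval the errors at frequencies above $\Gamma R$, with $\Gamma$ a constant, are smaller by a factor $R^{-\delta}$. Hence $R^{\delta}$ consecutive good intervals form one good interval for the splitting at $\Gamma R$. While the steps in \cite{CHKP} shrink, ours grow, and about $\log N$ repetitions cover a time $\exp(c\log^{2}N)$.
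\end{remark}

\begin{remark}
The work closest to ours in method is that of Su and Zhao \cite{SZ} on the defocusing cubic NLS in $H^{s}(\R^{3})$, $s>\frac12$. Two ideas used here appear there: pairing the mass of a high frequency wave with a low frequency conserved density through a band-limited weight, and an induction over $\log N$ frequency scales. Their argument also uses an interaction Morawetz inequality, which is not at our disposal. We apply the pairing to free waves only, and run the induction on the length of time intervals. The pairing descends from Kato's smoothing identity \cite{KATO} and from the two-point identities in \cite{TAO2} and \cite{PV}. The almost conservation of a truncated energy comes from the $I$-method \cite{CKSTT}. The space $V$ and the transfer argument in Proposition \ref{transfer} are from \cite{KT} and \cite{HHK}. The use of the bilinear Airy estimate for five comparable frequencies follows \cite{GRU} and \cite{TAO1}.
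\end{remark}

\section{preliminaries}

All functions of $(t,x)$ are real valued, and the letters $L,M,N,R$ denote powers of $2$. A function has spectrum in $\Omega$ if its Fourier transform in $x$ vanishes outside $\Omega$. Fix an even smooth function $\chi$, nonincreasing on $[0,\infty)$, which equals $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. Let $P_{\leq M}$ be the multiplier with symbol $\chi(\xi/M)$ and let $P_{M}=P_{\leq M}-P_{\leq M/2}$. The symbol of $P_{M}$ is supported in
$$A_{M}=\Big\{\xi:\frac M2\leq|\xi|\leq2M\Big\}.$$
We put $S(t)=e^{-t\partial_{x}^{3}}$ and call $S(t)f$ a free wave. Time intervals $I$ are compact, and $\|\cdot\|_{L^{p}_{I}}$ is the norm of $L^{p}(I\times\R)$. A solution is called smooth if it is continuous in time with values in every $H^{n}$.

We quote the local theory from \cite{GRU} for $k=3$ and from \cite{KPV} for $k\geq4$.

\begin{proposition}
\label{local}
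Let $s>s_{k}$ and $D>0$. There is $T_{0}=T_{0}(k,s,D)>0$ such that (\ref{maineq}) has a solution in $C([-T_{0},T_{0}]:H^{s})$ whenever $\|u_{0}\|_{H^{s}}\leq D$. It is unique in the auxiliary space of the cited papers and depends continuously on $u_{0}$. It is smooth if $u_{0}$ lies in every $H^{n}$.
\end{proposition}

Let $V(I)$ be the space of right continuous functions $w:I\to L^{2}$ for which
$$\|w\|_{V(I)}=\sup_{t\in I}\|w(t)\|_{2}+\sup_{t_{0}<\dots<t_{n}}\Big(\sum_{j=1}^{n}\|S(-t_{j})w(t_{j})-S(-t_{j-1})w(t_{j-1})\|_{2}^{2}\Big)^{\frac12}$$
is finite, the points $t_{j}$ being taken in $I$. This norm is invariant under translations in $x$. It does not increase under restriction to a subinterval or under Fourier multipliers bounded by $1$.

\begin{proposition}
\label{transfer}
Let $w,w'\in V(I)$ have spectra in symmetric sets $\Omega,\Omega'\subset[-2M,2M]$.
\begin{itemize}
\item[(i)] If $\Omega\subset A_{M}$, then $\|w\|_{L^{6}_{I}}\lesssim M^{-\frac16}\|w\|_{V(I)}$.
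\item[(ii)] Suppose that $g$ is bounded and that $\|g\,S(t)f\|_{L^{2}_{I}}\leq\lambda\|f\|_{2}$ for all $f$ with spectrum in $\Omega$. Then
$$\|gw\|_{L^{2}_{I}}\lesssim\lambda\log\Big(2+\lambda^{-1}|I|^{\frac12}\|g\|_{L^{\infty}_{I}}\Big)\|w\|_{V(I)}.$$
\item[(iii)] Suppose that $|\xi^{2}-\xi'^{2}|\geq cM^{2}$ for all $\xi\in\Omega$, $\xi'\in\Omega'$. Then, with a constant depending on $c$,
$$\|ww'\|_{L^{2}_{I}}\lesssim M^{-1}\log^{2}(2+|I|M^{3})\|w\|_{V(I)}\|w'\|_{V(I)}.$$
\end{itemize}
\end{proposition}

\begin{proof}
Let $\|w\|_{V(I)}=1$ and $\tilde w(t)=S(-t)w(t)$. Given $n\geq0$, put $t_{0}=\min I$. Let $t_{j+1}$ be the infimum of the $t>t_{j}$ with $\|\tilde w(t)-\tilde w(t_{j})\|_{2}>2^{-n}$, as long as such $t$ exist. Right continuity gives $t_{j+1}>t_{j}$ and $\|\tilde w(t_{j+1})-\tilde w(t_{j})\|_{2}\geq2^{-n}$, so the process stops after at most $4^{n}$ steps. Define $w_{n}(t)=S(t)\tilde w(t_{j})$, where $t_{j}$ is the last of these points not exceeding $t$. Then $\|w(t)-w_{n}(t)\|_{2}\leq2^{-n}$. Put $d_{0}=w_{0}$ and $d_{n}=w_{n}-w_{n-1}$. We can divide $I$ into $O(4^{n})$ intervals on each of which $d_{n}$ is a free wave with spectrum in $\Omega$ and $L^{2}$ norm $O(2^{-n})$.

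The Strichartz estimate $\||\partial_{x}|^{\frac16}S(t)f\|_{L^{6}(\R^{2})}\lesssim\|f\|_{2}$ of \cite{KPV91} gives $\|d_{n}\|_{L^{6}_{I}}\lesssim4^{\frac n6}2^{-n}M^{-\frac16}$. Summing over $n$ proves (i).

Under the hypothesis of (ii) we have $\|gd_{n}\|_{L^{2}_{I}}\lesssim\lambda$ for every $n$. Therefore
$$\|gw\|_{L^{2}_{I}}\lesssim(n+1)\lambda+2^{-n}|I|^{\frac12}\|g\|_{L^{\infty}_{I}},$$
and we choose $2^{n}$ comparable to $2+\lambda^{-1}|I|^{\frac12}\|g\|_{L^{\infty}_{I}}$.

For (iii), the map $(\xi,\xi')\mapsto(\xi+\xi',\xi^{3}+\xi'^{3})$ is at most two-to-one on $\Omega\times\Omega'$ and has Jacobian $3|\xi^{2}-\xi'^{2}|$. By Plancherel's theorem,
$$\|S(t)f\cdot S(t)f'\|_{L^{2}(\R^{2})}\lesssim M^{-1}\|f\|_{2}\|f'\|_{2}$$
for $f,f'$ with spectra in $\Omega,\Omega'$. We apply (ii) first with $g=S(t)f'$ and then with $g=w$. Both times $\|g\|_{L^{\infty}_{I}}$ is bounded by Bernstein's inequality.
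\end{proof}

We now fix the setting for the rest of this section. Let $\alpha,\beta>0$ and $m\geq1$ be such that
\begin{equation}
\label{exponents}
\beta\leq\frac12+\alpha,\qquad3\delta:=1-2\alpha-(k-2)\beta>0.
\end{equation}
Note that $2\alpha<1$ and $k\beta<2$. Implicit constants depend only on $k,\alpha,\beta,m$. Let $R_{0}\leq N$, where $R_{0}$ is sufficiently large in terms of these four numbers. Let $(a_{M})_{M\geq R_{0}}$ satisfy
\begin{equation}
\label{envelope}
M^{-m}\leq a_{M}\leq M^{\beta-\frac12},\qquad2^{-m}a_{M}\leq a_{2M}\leq2^{\frac14}a_{M}.
\end{equation}
In particular $a_{M}\leq M^{\alpha}$. Finally, let $u$ be a smooth solution of (\ref{maineq}) on $[0,T]$, with $\log T\leq\log^{2}R_{0}$. We assume that for all $t\in[0,T]$, all $M>R_{0}$ and all $R_{0}\leq R\leq N$
\begin{equation}
\label{control}
\|P_{M}u(t)\|_{2}\leq a_{M},\qquad\|P_{\leq R}u(t)\|_{2}\leq R^{\alpha},\qquad\|P_{\leq R}u(t)\|_{\infty}\leq R^{\beta}.
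\end{equation}
For $I\subset[0,T]$ and $M\geq R_{0}$ we then have $\log(2+|I|M^{3})\lesssim\log^{2}M$.

The low frequency part $v=P_{\leq L}u$ solves
\begin{equation}
\label{loweq}
v_{t}+v_{xxx}+\mu(v^{k+1})_{x}=-\mu\,\partial_{x}G_{L},\qquad G_{L}=P_{\leq L}(u^{k+1})-v^{k+1}.
\end{equation}
Multiplying by $2v$ we get
\begin{equation}
\label{masslaw}
(\partial_{t}+\partial_{x}^{3})(v^{2})=\partial_{x}\Big(3v_{x}^{2}-\frac{2(k+1)}{k+2}\mu v^{k+2}\Big)-2\mu v\,\partial_{x}G_{L}.
\end{equation}
Fix a power of two $\theta\leq\frac1{40k}$. We measure the interaction between the two parts of the solution by
$$\cN_{M}(I)=\sup_{\|\phi\|_{V(I)}\leq1}\Big|\int_{I}\int_{\R}\phi\,\partial_{x}P_{M}(u^{k+1})\,dx\,dt\Big|,\qquad\cE_{L}(I)=\sup_{\Phi}\Big|\int_{I}\int_{\R}\Phi\,P_{\leq L}u\,\partial_{x}G_{L}\,dx\,dt\Big|.$$
The second supremum runs over all measurable $\Phi(t,x)$ with $|\Phi|\leq1$ and spectrum in $[-\theta^{2}L,\theta^{2}L]$. Both quantities are subadditive when $I$ is divided into subintervals. By Duhamel's formula,
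\begin{equation}
\label{duhamel1}
\|P_{M}(u(t)-S(t)u_{0})\|_{2}\leq\cN_{M}([0,t]),
\end{equation}
\begin{equation}
\label{duhamel2}
\|P_{M}u\|_{V(I)}\leq a_{M}+3\,\cN_{M}(I)\qquad(M>R_{0}).
\end{equation}
For (\ref{duhamel1}) we test with a free wave. For (\ref{duhamel2}) we test with $\phi=\sum_{j}1_{[t_{j-1},t_{j})}S(t)f_{j}$, where $\sum_{j}\|f_{j}\|_{2}^{2}\leq1$. Such a $\phi$ has norm at most $3$ in $V(I)$.

\begin{definition}
Let $R_{0}\leq R\leq N$. An interval $I\subset[0,T]$ is called $R$-good if
$$\cE_{R}(I)\leq a_{R}^{2}\qquad\text{and}\qquad\cN_{M}(I)\leq a_{M}\quad\text{for all }M>R.$$
\end{definition}

The next proposition says that a fast wave passes the low frequency mass only once.

\begin{proposition}
\label{weight}
There is a power of two $K\geq16$, depending only on $k$, with the following property. If $I$ is $R$-good, $M\geq KR$ and $w\in V(I)$ has spectrum in $A_{M}$, then
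$$\|w\,P_{\leq R}u\|_{L^{2}_{I}}\lesssim(\log M)^{2}M^{-1}R^{\alpha}\|w\|_{V(I)}.$$
\end{proposition}

\begin{proof}
Put $v=P_{\leq R}u$. By Proposition \ref{transfer} (ii) and (\ref{control}) it is enough to show that $\|wv\|_{L^{2}_{I}}\lesssim M^{-1}R^{\alpha}$ for a free wave $w=S(t)f$ with $\|f\|_{2}=1$ and spectrum in $A_{M}$. All constants in the proof of this bound depend only on $k$.

Choose an even Schwartz function $\psi\geq0$ with integral $1$ and spectrum in $[-\theta^{2},\theta^{2}]$. Put
$$\kappa_{1}=\psi*\frac1{\pi(1+x^{2})},\qquad\kappa(x)=R\kappa_{1}(Rx).$$
Then $\kappa$ is even, has integral $1$ and spectrum in $[-\theta^{2}R,\theta^{2}R]$, and is comparable to $R(1+R^{2}x^{2})^{-1}$. In particular $\kappa(x-y)\lesssim(1+R^{2}y^{2})\kappa(x)$. So if $g$ is a fixed Schwartz function and $g_{\lambda}(x)=\lambda g(\lambda x)$, then
$$|g_{R}|\lesssim\kappa,\qquad|g_{\lambda}|*\kappa\lesssim\kappa\quad\text{for all }\lambda\geq R.$$
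The spectra of $v$ and $w$ allow us to write $v=g_{R}*v$, $v_{x}=R(g')_{R}*v$ and $w=M^{-1}h_{M}*w_{x}$ with fixed Schwartz functions $g,h$. The Cauchy-Schwarz inequality now gives the pointwise bounds
\begin{equation}
\label{bernstein}
v^{2}\lesssim\kappa*v^{2},\qquad\kappa*v_{x}^{2}\lesssim R^{2}\,\kappa*v^{2},\qquad M^{2}\,\kappa*w^{2}\lesssim\kappa*w_{x}^{2}.
\end{equation}

Define
$$\Phi(t,x)=\int_{-\infty}^{x}(\kappa*w^{2})(t,y)\,dy.$$
We have $0\leq\Phi\leq1$, and $\Phi$ has spectrum in $[-\theta^{2}R,\theta^{2}R]$ because $\Phi_{x}$ does. From $(\partial_{t}+\partial_{x}^{3})(w^{2})=3\partial_{x}(w_{x}^{2})$ we get $\Phi_{t}+\Phi_{xxx}=3\kappa*w_{x}^{2}$. Together with (\ref{masslaw}) this yields
\begin{align*}
\frac{d}{dt}\int\Phi v^{2}\,dx={}&3\int(\kappa*w_{x}^{2})v^{2}\,dx-\int(\kappa*w^{2})\Big(3v_{x}^{2}-\frac{2(k+1)}{k+2}\mu v^{k+2}\Big)\,dx\\
&-2\mu\int\Phi v\,\partial_{x}G_{R}\,dx.
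\end{align*}
Let $Y(t)=\int(\kappa*w^{2})v^{2}\,dx=\int w^{2}(\kappa*v^{2})\,dx$. By (\ref{bernstein}) the first term on the right is at least $cM^{2}Y$ for some $c>0$. By (\ref{bernstein}) and $|v|^{k}\leq R^{k\beta}\leq R^{2}$ the second is $O(R^{2}Y)$. If $K$ is large, the second term is absorbed by the first. Integrating over $I$ we find
$$\frac c2M^{2}\int_{I}Y\,dt\leq\sup_{t\in I}\|v(t)\|_{2}^{2}+2\,\cE_{R}(I)\leq3R^{2\alpha}.$$
Since $\int w^{2}v^{2}\,dx\lesssim Y$ by (\ref{bernstein}), the proof is complete.
\end{proof}

Let $I$ be $R$-good. A \emph{block of frequency $R$} is a convolution in $x$ of $P_{\leq R}u$ with a measure of total variation at most $1$. A \emph{block of frequency $M>R$} is a function $f\in V(I)$ with spectrum in $A_{M}$ and $\|f\|_{V(I)}\leq a_{M}$. Translates of blocks are blocks. By (\ref{envelope}), (\ref{control}) and Bernstein's inequality, every block $f$ of frequency $M\geq R$ satisfies
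\begin{equation}
\label{blocks}
\sup_{t\in I}\|f(t)\|_{2}\leq M^{\alpha},\qquad\|f\|_{L^{\infty}_{I}}\lesssim M^{\beta}.
\end{equation}

\begin{proposition}
\label{multi}
Let $I$ be $R$-good and let $f_{1},\dots,f_{k+2}$ be blocks of frequencies $M=M_{1}\geq M_{2}\geq\dots\geq M_{k+2}$, where $M\geq KR/\theta$ and $M_{2}>\theta M$. Let $|\Phi|\leq1$. If $k=3$, assume also that $\Phi$ has spectrum in $[-\theta M,\theta M]$. Then
\begin{equation}
\label{multibound}
\Big|\int_{I}\int_{\R}\Phi f_{1}\cdots f_{k+2}\,dx\,dt\Big|\lesssim(\log M)^{8}M^{-1-3\delta}a_{M}^{2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $a=a_{M}$ and recall that $-1-3\delta=-2+2\alpha+(k-2)\beta$. Call $f_{i}$ low if $M_{i}\leq\theta M/K$, and high otherwise. The blocks $f_{1}$ and $f_{2}$ are high, and every high block has frequency greater than $R$. By (\ref{envelope}) and Proposition \ref{transfer} (i), a high block satisfies
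$$\|f_{i}\|_{V(I)}\lesssim a,\qquad\|f_{i}\|_{L^{6}_{I}}\lesssim M^{-\frac16}a.$$
All blocks are $O(M^{\beta})$ pointwise. If $j\in\{1,2\}$ and $f_{i}$ is low, then
\begin{equation}
\label{pair}
\|f_{j}f_{i}\|_{L^{2}_{I}}\lesssim(\log M)^{4}M^{-1+\alpha}a.
\end{equation}
For $M_{i}=R$ this follows from Proposition \ref{weight}, applied to the translates of $f_{j}$, and Minkowski's inequality. For $M_{i}>R$ it follows from Proposition \ref{transfer} (iii) and $a_{M_{i}}\leq M^{\alpha}$.

If there are at least two low blocks, we pair two of them with $f_{1}$ and $f_{2}$ and put the other $k-2$ blocks in $L^{\infty}_{I}$. This gives (\ref{multibound}).

If there is exactly one low block, we pair it with $f_{1}$. We put three of the other blocks in $L^{6}_{I}$ and the remaining $k-3$ in $L^{\infty}_{I}$. The result is
\begin{equation}
\label{onelow}
(\log M)^{4}M^{-1+\alpha}a\cdot M^{-\frac12}a^{3}\cdot M^{(k-3)\beta},
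\end{equation}
which suffices because $a^{2}\leq M^{\alpha+\beta-\frac12}$.

If all blocks are high and $k\geq4$, we put six of them in $L^{6}_{I}$ and obtain $M^{-1}a^{6}M^{(k-4)\beta}$. This suffices because $a^{4}\leq M^{2\alpha+2\beta-1}$.

There remains the case of five high blocks, with $k=3$. Divide $[0,2M]$ into $400$ intervals of equal length, and decompose each block according to the interval that contains $|\xi|$. This does not increase the norms in $V(I)$. Consider one of the $400^{5}$ resulting integrals. If it is not zero, there are points $\xi_{1},\dots,\xi_{5}$ in the supports of the Fourier transforms of its five factors with $|\xi_{1}+\dots+\xi_{5}|\leq\theta M$. Let $\xi^{*}\geq\frac M2$ be the largest and $\xi_{*}$ the smallest of the $|\xi_{i}|$. At least three of the $\xi_{i}$ have the same sign, so $3\xi_{*}-2\xi^{*}\leq\theta M$, and hence $\xi^{*}-\xi_{*}\geq\frac M8$. On the spectra of the two corresponding factors we thus have $\big||\xi|-|\xi'|\big|\geq\frac M{10}$. By Proposition \ref{transfer} (iii) and $a\leq M^{\alpha}$, their product obeys the bound in (\ref{pair}). With the other three factors in $L^{6}_{I}$ we arrive at (\ref{onelow}) again.
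\end{proof}

We put $\Gamma=K/\theta^{2}$. The last proposition of this section shows that on a good interval the interaction is smaller than the definition requires.

\begin{proposition}
\label{step}
Let $I$ be $R$-good. There is $C_{*}=C_{*}(k,\alpha,\beta,m)$ such that
\begin{align}
\label{stepN}
a_{L}\,\cN_{L}(I)&\leq L^{-\delta}a_{L}^{2}+C_{*}|I|R^{4}\qquad(L>R),\\
\label{stepE}
\cE_{L}(I)&\leq L^{-\delta}a_{L}^{2}+C_{*}|I|R^{4}\qquad(L\geq R).
\end{align}
If $L\geq\Gamma R$, the term $C_{*}|I|R^{4}$ can be omitted in both inequalities. If $L\geq\Gamma R$, $k\geq4$ and $I=[t,t']$, then also
\begin{equation}
\label{stepH}
|E(P_{\leq L}u(t'))-E(P_{\leq L}u(t))|\leq L^{2-\delta}a_{L}^{2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $u=\sum_{M\geq R}u_{M}$ with $u_{R}=P_{\leq R}u$ and $u_{M}=P_{M}u$ for $M>R$. The series converges in every $H^{n}$, uniformly in time. By (\ref{duhamel2}), each $\frac14u_{M}$ is a block.

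We begin with two observations. Consider the integral over $I\times\R$ of $\Phi$ times at most $2k+2$ blocks. Let $M$ be their largest frequency, and suppose that $|\Phi|\leq1$ and that $\Phi$ has spectrum in $[-\theta M,\theta M]$.

First, if $M>R$, the integral vanishes unless the second largest frequency exceeds $\theta M$. Indeed, otherwise the product of $\Phi$ and the other blocks has spectrum in $|\xi|\leq(4k+3)\theta M<\frac M2$. So for $k+2$ blocks and $M\geq KR/\theta$ the bound (\ref{multibound}) always holds.

Second, for $k+2$ blocks and $M<KR/\theta$, the integral is $O(|I|R^{2\alpha+k\beta})=O(|I|R^{3})$ by (\ref{blocks}).

For given $M$ there are $O((\log M)^{2k+2})$ choices of the frequencies. By (\ref{envelope}), $a_{M}^{2}\lesssim(M/L)^{\frac12}a_{L}^{2}$ for $M\geq\max\{\theta L,R\}$, and so
\begin{equation}
\label{sum}
L\sum_{M\geq\max\{\theta L,R\}}(\log M)^{2k+10}M^{-1-3\delta}a_{M}^{2}\lesssim L^{-2\delta}a_{L}^{2}.
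\end{equation}
Since $R_{0}$ is large, a constant times the right side is at most $L^{-\delta}a_{L}^{2}$.

To prove (\ref{stepN}), let $\|\phi\|_{V(I)}\leq1$. Then $f=\frac{a_{L}}{2L}\partial_{x}P_{L}\phi$ is a block of frequency $L$, and
$$a_{L}\int_{I}\int_{\R}\phi\,\partial_{x}P_{L}(u^{k+1})\,dx\,dt=-2L\int_{I}\int_{\R}fu^{k+1}\,dx\,dt.$$
Expanding $u^{k+1}$ gives integrals of $k+2$ blocks with $\Phi=1$ and largest frequency $M\geq L$. Those with $M\geq KR/\theta$ are summed by (\ref{sum}). The others occur only if $L<\Gamma R$. Their number is bounded, so they contribute $O(|I|R^{4})$.

To prove (\ref{stepE}), we expand $P_{\leq L}u=\sum P_{\leq L}u_{M_{0}}$ and
$$G_{L}=\sum_{M_{1},\dots,M_{k+1}}\Big[P_{\leq L}\Big(\prod_{i=1}^{k+1}u_{M_{i}}\Big)-\prod_{i=1}^{k+1}P_{\leq L}u_{M_{i}}\Big].$$
The bracket is zero if all $M_{i}\leq\theta L$. In every other bracket we treat the two terms separately. The operator $\partial_{x}P_{\leq L}$ is a convolution with a kernel of $L^{1}$ norm $O(L)$. The same is true of $\partial_{x}$ acting on the second product, whose spectrum lies in $|\xi|\leq2(k+1)L$. Each term therefore contributes $O(L)$ times an average of integrals of $\Phi$ times $k+2$ blocks. Their largest frequency is $M>\theta L$, so $\Phi$ has spectrum in $[-\theta M,\theta M]$. We conclude as before. If $L\geq\Gamma R$, then $M>KR/\theta$ in all terms.

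Finally, let $v=P_{\leq L}u$. Equation (\ref{loweq}) gives
$$\frac d{dt}E(v)=\mu\int v_{xx}\,\partial_{x}G_{L}\,dx+\int v^{k+1}\,\partial_{x}G_{L}\,dx.$$
The first term is estimated as in the proof of (\ref{stepE}), with $\Phi=1$. It carries an additional factor $O(L^{2})$, because $\partial_{x}^{2}P_{\leq L}u_{M_{0}}$ is $O(L^{2})$ times a block.

In the second term the same expansion leads to $O(L)$ times averages of integrals of $2k+2$ blocks, with largest frequency $M>\theta L\geq KR/\theta$. We may assume that the second largest frequency exceeds $\theta M$. The $k+1$ blocks that come from $v^{k+1}$ have frequency at most $2L$. By (\ref{blocks}), the product of the $k$ blocks of smallest frequency is therefore $O(L^{k\beta})=O(L^{2})$. We use this product, normalized, as $\Phi$ in Proposition \ref{multi}. This is allowed since $k\geq4$.

By (\ref{sum}) both terms contribute $O(L^{2-2\delta}a_{L}^{2})$, which proves (\ref{stepH}).
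\end{proof}

\section{proof of theorem \ref{main}}

\begin{proof}
The equation is invariant under $u(t,x)\mapsto u(-t,-x)$, so we consider only positive times. It is enough to prove (\ref{growth}) at time $T\geq2$, and with the same bound on $[0,T]$, for smooth solutions on $[0,T]$ with $\|u_{0}\|_{H^{s}}\leq D$. Indeed, for general $u_{0}$ the data $P_{\leq L}u_{0}$ lie in every $H^{n}$ and converge to $u_{0}$ in $H^{s}$, and $P_{\leq L}$ increases neither the $H^{s}$ norm nor the $L^{2}$ norm. The bound lets us apply Proposition \ref{local} with one fixed time step on all of $[0,T]$ and pass to the limit.

Below, the constants $b,C_{0},C_{1}\geq1$ may depend on $k,s,D$ and, in case (b), on a lower bound for $\|Q\|_{2}-\|u_{0}\|_{2}$. The parameter $N$ is large in terms of all of these.

\medskip

We split $u$ into $v=P_{\leq N}u$ and $(1-P_{\leq N})u$. In case (a) we put $r=0$, $C_{0}=1$ and $Z(t)=\|v(t)\|_{2}^{2}$. In cases (b) and (c) we put $r=1$ and $Z(t)=E(v(t))$. In these two cases $\|v(t)\|_{2}\leq\|u_{0}\|_{2}$, and there is $C_{0}$ such that
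\begin{equation}
\label{coercive}
\|v_{x}(t)\|_{2}^{2}+\|v(t)\|_{k+2}^{k+2}\leq C_{0}Z(t).
\end{equation}
This is clear in case (c). In case (b) it follows from the sharp Gagliardo-Nirenberg inequality $\|f\|_{6}^{6}\leq3\|Q\|_{2}^{-4}\|f\|_{2}^{4}\|f_{x}\|_{2}^{2}$, see \cite{WEI}.

Let $\rho=\max\{0,r-s\}$. There is $b$ such that the two parts of the data satisfy
\begin{equation}
\label{data}
Z(0)\leq b^{2}N^{2\rho},\qquad\|P_{M}u_{0}\|_{2}\leq bM^{-s}\quad(M>N).
\end{equation}
For the potential energy we used $\|f\|_{k+2}^{k+2}\lesssim\|f\|_{\dot H^{s_{k}}}^{k}\|f_{x}\|_{2}^{2}$, which follows from Sobolev embedding and interpolation. Define
$$a_{M}=4C_{0}^{\frac12}bN^{\rho}M^{-r}\quad(M\leq N),\qquad a_{M}=a_{N}\Big(\frac MN\Big)^{-s}\quad(M\geq N),$$
and
$$F(t)=\max\Big\{\frac{Z(t)}{4b^{2}N^{2\rho}},\ \sup_{M>N}\frac{\|P_{M}u(t)\|_{2}}{a_{M}}\Big\}.$$
Since $\rho-r+s\geq0$, we have $a_{M}\geq4bM^{-s}$ for $M\geq N$. Hence $F(0)\leq\frac14$ by (\ref{data}), and $F$ is continuous because $u$ is smooth. We will find $c_{*}=c_{*}(k,s)>0$ such that, for large $N$ and
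\begin{equation}
\label{time}
\log T\leq c_{*}\log^{2}N,
\end{equation}
the bound $F\leq1$ on an interval $[0,T']\subset[0,T]$ implies $F\leq\frac12$ on that interval. It then follows that $F\leq1$ on $[0,T]$.

\medskip

Suppose that $F\leq1$ on $[0,T']$. We first check that the setting of Section 2 applies on this interval. For $M\leq N$ the symbol of $P_{M}$ lies between $0$ and $\chi(\xi/N)$, so
$$\|P_{M}u\|_{2}\leq\Big(\frac2M\Big)^{r}\|\partial_{x}^{r}v\|_{2}\leq a_{M}.$$
Next, for all $R\leq N$ we have
\begin{equation}
\label{lowbounds}
\|P_{\leq R}u\|_{2}\leq C_{1}N^{\alpha_{0}},\qquad\|P_{\leq R}u\|_{\infty}\leq C_{1}N^{\beta_{0}},
\end{equation}
where
$$(\alpha_{0},\beta_{0})=\Big(\rho,\frac12+\rho\Big)\ \text{ in case (a)},\qquad(\alpha_{0},\beta_{0})=\Big(0,\frac{4\rho}{k+4}\Big)\ \text{ in cases (b), (c)}.$$
In case (a) this is Bernstein's inequality. In the other cases it follows from the conservation of mass, from (\ref{coercive}) and from
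$$\|v\|_{\infty}^{\frac{k+4}2}\lesssim\|v\|_{k+2}^{\frac{k+2}2}\|v_{x}\|_{2}.$$
These exponents satisfy
\begin{equation}
\label{subcritical}
2\alpha_{0}+(k-2)\beta_{0}<1,\qquad\beta_{0}\leq\frac12+\alpha_{0},\qquad\rho-r\leq\beta_{0}-\frac12.
\end{equation}
In case (a) the first inequality says $\rho<\frac16$, and the other two are equalities. In cases (b) and (c) the first inequality is equivalent to $s>\frac{3(k-4)}{4(k-2)}$, which for $k=4$ reads $s>0$. It implies the second. The third is equivalent to $\rho\leq1-s_{k}$, which holds because $s>s_{k}$.

We put $m=\max\{1,s\}$, $\alpha=\alpha_{0}+\varepsilon$ and $\beta=\beta_{0}+\varepsilon$, with $\varepsilon>0$ so small that (\ref{exponents}) holds. By (\ref{subcritical}) we can choose $\gamma\in(0,1)$ so close to $1$ that
$$\frac{\alpha_{0}}\gamma<\alpha,\qquad\frac{\beta_{0}}\gamma<\beta,\qquad\frac\rho\gamma-r<\beta-\frac12.$$
Let $R_{0}$ be the power of two in $[N^{\gamma},2N^{\gamma})$. For $M\geq R_{0}$ we have
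$$M^{-m}\leq a_{M}\leq4C_{0}^{\frac12}bM^{\frac\rho\gamma-r},$$
and $a_{2M}/a_{M}$ equals $2^{-r}$ or $2^{-s}$. Together with (\ref{lowbounds}) this gives (\ref{envelope}) and (\ref{control}) for large $N$. We require $c_{*}\leq\gamma^{2}$, so that $\log T\leq\log^{2}R_{0}$. All intervals considered below lie in $[0,T']$.

\medskip

We now determine the first time step. We claim that every interval of length at most
$$\tau_{0}=R_{0}^{-2m-5}$$
is $R_{0}$-good. Since $u$ is smooth, $\cN_{M}(I)\leq C_{u}|I|M^{-m}$ and $\cE_{R_{0}}(I)\leq C_{u}|I|$, with a constant $C_{u}$ that depends on $u$ and $R_{0}$ but not on $M$ or $I$. So all sufficiently short intervals are $R_{0}$-good.

Suppose that all intervals of length at most $\tau$ are $R_{0}$-good, where $\tau\leq\tau_{0}$, and let $I$ be one of them. For large $N$ and $R_{0}\leq L\leq\Gamma R_{0}$ we have
$$C_{*}|I|R_{0}^{4}\leq\frac14(\Gamma R_{0})^{-2m}\leq\frac14a_{L}^{2},$$
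and also $R_{0}^{-\delta}\leq\frac14$. Proposition \ref{step} therefore gives $\cE_{R_{0}}(I)\leq\frac12a_{R_{0}}^{2}$ and $\cN_{L}(I)\leq\frac12a_{L}$ for all $L>R_{0}$. By subadditivity, all intervals of length at most $2\tau$ are $R_{0}$-good. Finitely many doublings prove the claim.

\medskip

Next we enlarge the time step by raising the splitting frequency. Put
$$J=\lfloor R_{0}^{\delta}\rfloor,\qquad R_{j}=\Gamma^{j}R_{0},\qquad\tau_{j}=J^{j}\tau_{0}.$$
We show by induction that, as long as $R_{j}\leq N$, every interval of length at most $\tau_{j}$ is $R_{j}$-good. The case $j=0$ was just proved. Assume the statement for $j$, and let $R_{j+1}\leq N$. If $|I|\leq\tau_{j}$, Proposition \ref{step} with $R=R_{j}$ gives
$$\cE_{R_{j+1}}(I)\leq\frac{a_{R_{j+1}}^{2}}J,\qquad\cN_{L}(I)\leq\frac{a_{L}}J\quad\text{for all }L>R_{j+1}.$$
An interval of length at most $\tau_{j+1}$ can be divided into $J$ intervals of length at most $\tau_{j}$. By subadditivity it is $R_{j+1}$-good, and the induction is complete.

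Let $j$ be the largest index with $\Gamma R_{j}\leq N$. Then
$$j\geq\frac{(1-\gamma)\log N}{\log\Gamma}-3,\qquad\log\tau_{j}=j\log J-(2m+5)\log R_{0}.$$
Hence $\log\tau_{j}\geq c_{*}\log^{2}N$ for large $N$, if $c_{*}=c_{*}(k,s)$ is small enough. By (\ref{time}), every interval $[0,t]$ with $t\leq T'$ is $R_{j}$-good.

\medskip

We apply Proposition \ref{step} once more, with $I=[0,t]$, $R=R_{j}$ and $L\geq N\geq\Gamma R_{j}$. For the rough part, (\ref{duhamel1}) and (\ref{stepN}) give
\begin{equation}
\label{linear}
\|P_{M}(u(t)-S(t)u_{0})\|_{2}\leq M^{-\delta}a_{M}\qquad(M>N),
\end{equation}
and so $\|P_{M}u(t)\|_{2}\leq\frac12a_{M}$. For the large part we use (\ref{masslaw}) and (\ref{stepE}) with $\Phi=1$ in case (a), and (\ref{stepH}) in the other cases. They give
$$|Z(t)-Z(0)|\leq2N^{2r-\delta}a_{N}^{2}=32C_{0}b^{2}N^{2\rho-\delta}\leq b^{2}N^{2\rho}$$
for large $N$. Thus $F\leq\frac12$ on $[0,T']$, as we wanted to show.

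It follows that (\ref{lowbounds}) and (\ref{linear}) hold on all of $[0,T]$. Writing
$$u(t)=v(t)+S(t)(1-P_{\leq N})u_{0}+\sum_{M>N}P_{M}(u(t)-S(t)u_{0})$$
we obtain
$$\sup_{0\leq t\leq T}\|u(t)\|_{H^{s}}\lesssim N^{|s|+\alpha}+D+\sum_{M>N}M^{s-\delta}a_{M}\lesssim D+N^{|s|+1}.$$
All our conditions on $N$ hold if $N\geq N_{*}$, for some $N_{*}$ independent of $T$, and if (\ref{time}) is satisfied. The smallest such $N$ is at most $2N_{*}\exp\big(\sqrt{c_{*}^{-1}\log T}\big)$. This proves (\ref{growth}) and the theorem.
\end{proof}

\end{document}
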